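\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[marginratio=1:1,height=597pt,width=460pt,tmargin=117pt]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Fq}{\mathbb{F}_{q}}
\newcommand{\Fpbar}{\overline{\mathbb{F}_{p}}}
\newcommand{\Qp}{\mathbb{Q}_{p}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\soc}{\mathrm{soc}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Admissible representations with no model over a finite field]{On admissible irreducible modulo $p$ representations of $GL_{2}(F)$ with no model over a finite field}
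\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F\neq\Qp$ be a non-archimedean local field of residue characteristic $p$. We construct admissible irreducible supersingular representations of $GL_{2}(F)$ over $\Fpbar$ which are not defined over any finite field. This answers two rationality questions of Abe, Henniart, Herzig and Vign\'eras in the negative. The construction moves the twisting scalars of Le and Ghate--Sheth from the socle of a representation to its relations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field whose residue field $\Fq$ has characteristic $p$. A continuous finite dimensional representation of the absolute Galois group of $F$ over $\Fpbar$ has finite image, so it is defined over a finite field. By the work of Barthel--Livn\'e and Breuil (\cite{BL94}, \cite{Bre03}), the admissible irreducible representations of $GL_{2}(\Qp)$ over $\Fpbar$ are defined over finite fields as well. Abe, Henniart, Herzig and Vign\'eras asked whether this persists for reductive groups over $F$ (\cite{AHHV}, end of Section 1). Their first question is whether every admissible irreducible representation in characteristic $p$ is defined over a finitely generated field. Their second is whether every supercuspidal representation with central character of finite order is defined over a finite field. Henniart and Vign\'eras reduced such descent problems to the case of supercuspidal, or equivalently supersingular, representations (\cite{HV19}, Section I).

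We show that both questions have a negative answer for $GL_{2}(F)$ whenever $F\neq\Qp$. There is no restriction on $p$ or on the characteristic of $F$. More precisely, we find a finite field $k$ such that every sequence $\lambda=(\lambda_{1},\lambda_{2},\ldots)$ in an extension $E$ of $k$ gives rise to an \emph{admissible} absolutely irreducible supersingular representation $\pi(\lambda)$ over $E$ with trivial central character. Different sequences give non-isomorphic representations, and the smallest extension of $k$ over which $\pi(\lambda)$ is defined is $k(\lambda_{1},\lambda_{2},\ldots)$ (Theorems \ref{existence} and \ref{main}). Thus every countable extension of $k$ occurs as a minimal field of definition, and there are uncountably many supersingular representations over $k$ itself. We also obtain counterexamples to the first question for $GL_{n}(F)$ and many other groups.

The known constructions of supersingular representations of $GL_{2}(F)$ by diagrams go back to Pa\v sk\=unas and Breuil--Pa\v sk\=unas (\cite{Pas04}, \cite{BP12}). The families in \cite{BP12} and \cite{She22} are told apart by finitely many parameters. Hu found non-isomorphic supersingular representations attached to the same Diamond diagram, and so showed that there are further parameters (\cite{Hu10}). However, finitely many elements of $\Fpbar$ always lie in a finite field. Infinite sequences of parameters appear in the work of Le (\cite{Le19}) and Ghate--Sheth (\cite{GS20}), and in its extensions to other fields $F$ (\cite{GLS23}, \cite{LS26}, see also \cite{Hua26}). Sequences generating a large field are used in \cite{Le19}, \cite{GLS23} and \cite{LS26} to violate Schur's lemma. The irreducible representations built from these infinite sequences are not admissible.

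Let $\mathcal{O}$ be the ring of integers of $F$ and $\varpi$ a uniformizer. We work with $G=PGL_{2}(F)$ and $K=PGL_{2}(\mathcal{O})$. Let $I$, $I_{1}$ and $K_{n}$ ($n\geq 1$) be the images in $K$ of the upper triangular Iwahori, pro-$p$ Iwahori and $n$-th principal congruence subgroups. Then $I=H\ltimes I_{1}$, where $H\cong\Fq^{\times}$ consists of diagonal matrices. Put $s=\smat{0}{1}{1}{0}$ and $\Pi=\smat{0}{1}{\varpi}{0}$. The element $\Pi$ has order $2$ in $G$, normalizes $I$, and acts on $H$ by inversion. With $N=I\rtimes\langle\Pi\rangle$, the group $G$ is the amalgam $K*_{I}N$ (\cite{Ser80}, Chapter II, Section 1). So a smooth action of $G$ amounts to smooth actions of $K$ and $N$ which agree on $I$. Elements of a compactly induced representation are written as sums of symbols $[\gamma,x]=\gamma\otimes x$.

All representations below are smooth, and coefficient fields contain $\Fq$ unless stated otherwise. Extension of scalars to $E$ is denoted by a subscript. A representation $\pi$ over $E$ has a \emph{model} over a subfield $L$, or is \emph{defined} over $L$, if $\pi\cong\pi'_{E}$ for a representation $\pi'$ over $L$.

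By a weight we mean an irreducible representation of $K$ over $\Fq$, or a scalar extension of one. We recall some standard facts (\cite{BL94}, and \cite{Pas04}, Section 3). Weights are absolutely irreducible and finite in number. For a weight $\sigma$, the space $\sigma^{I_{1}}$ is a line on which $I$ acts by a character $\chi_{\sigma}$. A character $\chi$ of $I$ comes from exactly one weight if $\chi\neq\chi^{-1}$. If $\chi=\chi^{-1}$, it comes from two weights, of dimensions $1$ and $q$, whose direct sum is $\Ind_{I}^{K}\chi$. We write $\sigma^{s}$ for the unique weight \emph{different from} $\sigma$ with $\chi_{\sigma^{s}}=\chi_{\sigma}^{-1}$. An absolutely irreducible representation of $G$ is \emph{supersingular} if it is a quotient of $(\text{c-}\Ind_{K}^{G}\sigma)/T$ for some weight $\sigma$, where $T$ is the Hecke operator of Barthel--Livn\'e.

Le and Ghate--Sheth take infinitely many copies of an injective $K$-representation, twist the action of $\Pi$ on the $i$-th copy by a scalar $\lambda_{i}$, and glue along the amalgam. Irreducibility is then checked on the $K$-socle, which is infinite dimensional. We use the same twisting and gluing on a \emph{single} copy. The room for infinitely many scalars comes from the theorem of Hu, Schraen and Wu that supersingular representations are not finitely presented when $F\neq\Qp$ (\cite{Hu12}, \cite{Sch15}, \cite{Wu21}). New relations therefore occur arbitrarily far from a generator $v$. We twist the action at one such relation after another, so that the $i$-th one takes the form $r_{i}v=\lambda_{i}v$ while the socle and the earlier relations stay as they are.

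\section{Gluings on an injective envelope}

Let $\Omega$ be the smooth injective $K$-envelope over $\Fq$ of $\bigoplus_{\sigma}\sigma$, where every weight occurs once. It is admissible. For each $\sigma\subseteq\Omega$, fix a non-zero vector $v_{\sigma}\in\sigma^{I_{1}}$. The next lemma is a variant of the construction in \cite{Pas04}.

\begin{lemma}\label{envelope}
The $K$-action on $\Omega$ extends to a $G$-action such that $\Omega$ is injective as an $N$-representation and $\Pi v_{\sigma}=v_{\sigma^{s}}$ for every weight $\sigma$.
\end{lemma}

\begin{proof}
Let $D=\Omega^{I_{1}}$. By Frobenius reciprocity and injectivity, the dimension of the $\chi$-eigenspace $D^{\chi}$ is the length of $\Ind_{I}^{K}\chi$. The dual of $\Ind_{I}^{K}\chi$ is $\Ind_{I}^{K}\chi^{-1}$, so $\dim D^{\chi}=\dim D^{\chi^{-1}}$. If $\chi=\chi^{-1}=\chi_{\sigma}$, then $v_{\sigma},v_{\sigma^{s}}$ is a basis of $D^{\chi}$. Hence $D$ has a basis of eigenvectors containing all the $v_{\sigma}$, with a fixed point free involution which inverts the eigencharacters and exchanges $v_{\sigma}$ and $v_{\sigma^{s}}$. Let $\Pi$ act on $D$ by this involution, and let $D_{+}$ be spanned by one basis vector from each orbit.

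Since $H$ has order prime to $p$, the smooth induction $\Omega'=\Ind_{H}^{N}D_{+}$ is injective for $N$, and so for the open subgroup $I$. Its space of $I_{1}$-invariants is $\Ind_{H}^{N/I_{1}}D_{+}$, which is isomorphic to $D$ as an $N$-representation. Thus $\Omega$ and $\Omega'$ are both injective $I$-envelopes of $D$. Transporting the $N$-action along an $I$-isomorphism $\Omega'\cong\Omega$ which is the identity on $D$ proves the lemma.
\end{proof}

We fix this action. For $P\in\{I,K,N\}$, the $P$-representation $\Omega$ is a direct summand of a finite sum of copies of $C^{\infty}(P,\Fq)$. Therefore $\Omega_{E}$ is injective for $P$ over every field $E$.

A \emph{gluing} over $E$ is a pair $g=(g_{K},g_{N})$ of $I$-endomorphisms of $\Omega_{E}$ which are the identity on $\Omega_{E}^{K_{1}}$. Such endomorphisms are injective on $I_{1}$-invariants, hence injective. They preserve the finite dimensional spaces $\Omega_{E}^{K_{n}}$, hence are bijective. A gluing defines a new action of $G$ on $\Omega_{E}$, in which
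\begin{equation*}
\gamma\in K\ \text{acts by}\ g_{K}^{-1}\gamma g_{K}\qquad\text{and}\qquad\gamma\in N\ \text{acts by}\ g_{N}^{-1}\gamma g_{N}.
\end{equation*}
For this action, $\Omega_{E}$ is still injective for $K$ and $N$. The actions of $I$ on $\Omega_{E}$, of $K$ on $\Omega_{E}^{K_{1}}$, and of $N$ on $\Omega_{E}^{I_{1}}$ do not depend on $g$. In particular, the $K$-socle is always $\bigoplus_{\sigma}\sigma$, and $\Pi v_{\sigma}=v_{\sigma^{s}}$.

We regard a gluing over $E$ as a gluing over every extension of $E$. Two gluings \emph{agree to level} $n$ if they have the same restriction to the $K_{n}$-invariants.

\begin{lemma}\label{persist}
Suppose that $rx=y$ for the action defined by a gluing $g$ over $E$, where $r\in E[G]$ and $x,y\in\Omega_{E}$. If $n$ is large enough, then $rx=y$ for every gluing over an extension of $E$ which agrees with $g$ to level $n$.
\end{lemma}

\begin{proof}
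Write the group elements occurring in $r$ as words in $K\cup N$. To compute $rx$, one applies $g_{K}^{\pm1}$, $g_{N}^{\pm1}$ and the original actions of $K$ and $N$ finitely many times. Take $n$ such that $K_{n}$ fixes all the vectors met in this computation.
\end{proof}

We now find a set of gluings on which irreducibility is automatic.

\begin{lemma}\label{good}
There exist a finite extension $k$ of $\Fq$, a gluing $g^{0}$ over $k$, an integer $n_{0}\geq1$, a set $\Sigma$ of weights, a weight $\sigma_{0}\in\Sigma$, and elements $e_{\sigma}\in k[G]$ for $\sigma\in\Sigma$, with the following property. Let $g$ be a gluing over an extension of $k$ which agrees with $g^{0}$ to level $n_{0}$, and let $\pi_{g}$ be the $G$-representation generated by $v:=v_{\sigma_{0}}$ for the action defined by $g$. Then
\begin{enumerate}
\item $\soc_{K}\pi_{g}=\bigoplus_{\sigma\in\Sigma}\sigma$,
\item $e_{\sigma}v_{\sigma}=v$ for all $\sigma\in\Sigma$, and
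\item $\pi_{g}$ is admissible, absolutely irreducible and supersingular.
\end{enumerate}
\end{lemma}

\begin{proof}
For a gluing $g$, let $\mathcal{A}(g)$ be the set of pairs $(\sigma,\sigma')$ such that $v_{\sigma'}$ lies in the $G$-representation generated by $v_{\sigma}$. This is a reflexive and transitive relation on a finite set. Among all gluings over all fields, pick a gluing $g$, over $E$ say, for which $\mathcal{A}:=\mathcal{A}(g)$ has the largest cardinality.

We first replace $E$ by a finite field. For $(\sigma,\sigma')\in\mathcal{A}$, choose $r_{\sigma,\sigma'}\in E[G]$ with $r_{\sigma,\sigma'}v_{\sigma}=v_{\sigma'}$. Choose $n$ as in the proof of Lemma \ref{persist} for all these identities. Let $A\subseteq E$ be the $\Fq$-algebra generated by the coefficients of the $r_{\sigma,\sigma'}$ and by the matrix entries of $g_{K}^{\pm1}$ and $g_{N}^{\pm1}$ in a basis of $\Omega^{K_{n}}$. The identities are then computed inside $\Omega^{K_{n}}\otimes A$. As $A$ is finitely generated, its quotient $k$ by a maximal ideal is finite. The reductions of $g_{K}$ and $g_{N}$ are $I$-automorphisms of $\Omega_{k}^{K_{n}}$, and by injectivity they extend to a gluing $g^{0}$ over $k$. The reduced identities hold for $g^{0}$.

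By Lemma \ref{persist}, they hold for every gluing $g'$ which agrees with $g^{0}$ to some level $n_{0}$. For such $g'$ we have $\mathcal{A}(g')\supseteq\mathcal{A}$, and so $\mathcal{A}(g')=\mathcal{A}$ by maximality. Choose $\sigma_{0}$ such that $\Sigma=\{\sigma:(\sigma_{0},\sigma)\in\mathcal{A}\}$ is minimal for inclusion. Transitivity and minimality give $(\sigma,\sigma_{0})\in\mathcal{A}$ for all $\sigma\in\Sigma$. Taking $e_{\sigma}$ to be the reduction of $r_{\sigma,\sigma_{0}}$, we obtain (1) and (2).

It remains to prove (3) for a gluing $g$ as in the statement. Admissibility is inherited from $\Omega$. A non-zero subrepresentation of $\pi_{g}$ contains some $v_{\sigma}$ with $\sigma\in\Sigma$ by (1), and hence contains $v$ by (2). The same applies after any extension of scalars, so $\pi_{g}$ is absolutely irreducible. Finally, by the formula for $T$ (see \cite{Wu21}, Section 2), the space $T[1,\sigma_{0}]$ lies in the $K$-span of $[\Pi,v]$. Its image in $\pi_{g}$ is therefore a quotient of $\sigma_{0}$ contained in the $K$-span of $\Pi v$, which is $\sigma_{0}^{s}$. As $\sigma_{0}^{s}\neq\sigma_{0}$, the image is zero and $\pi_{g}$ is supersingular.
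\end{proof}

We fix the data of Lemma \ref{good}, and call a gluing over an extension of $k$ \emph{good} if it agrees with $g^{0}$ to level $n_{0}$.

\section{Relations and the twisted action}

For the rest of the paper, assume that $F\neq\Qp$. Let $g$ be a good gluing over $E$, and let $G$ act on $\Omega_{E}$ through $g$. Put $P_{j}=K$ for even $j$ and $P_{j}=N$ for odd $j$. Define finite dimensional subspaces of $\pi_{g}$ by
\begin{equation*}
X_{0}:=\sigma_{0}\qquad\text{and}\qquad X_{j+1}:=E[P_{j+1}]X_{j}.
\end{equation*}
They increase with $j$, and their union is $\pi_{g}$. For $j\geq1$, the space $X_{j-1}$ is stable under $P_{j+1}=P_{j-1}$. The \emph{relations at step} $j$ form the $P_{j+1}$-representation
\begin{equation*}
R_{j}:=\ker\Big(\Ind_{I}^{P_{j+1}}(X_{j}/X_{j-1})\twoheadrightarrow X_{j+1}/X_{j-1}\Big),
\end{equation*}
where the map sends $[\gamma,x]$ to $\gamma x$.

The following proposition restates the theorem of Hu, Schraen and Wu. When $F$ has characteristic $p$, the result and the use of the operator $\Theta$ below are due to Hu (\cite{Hu12}). We give the proof in that case because we need coefficient fields other than $\Fpbar$.

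\begin{proposition}\label{relations}
We have $R_{j}\neq0$ for infinitely many $j$.
\end{proposition}

\begin{proof}
The formation of $R_{j}$ commutes with extension of scalars, so we may take $E$ algebraically closed. Write $\pi=\pi_{g}$, and suppose that $R_{j}=0$ for all $j\geq m$, where $m\geq1$.

\smallskip
\emph{Suppose that $F$ has characteristic $0$.} Define subspaces $C_{j}$ of $C=\text{c-}\Ind_{K}^{G}\sigma_{0}$ by the same recursion, starting from $[1,\sigma_{0}]$. Let $\pi'$ be the quotient of $C$ by the subrepresentation generated by the finite dimensional space $\ker(C_{m}\to X_{m})$, and let $X_{j}'$ be the image of $C_{j}$ in $\pi'$. The map $X_{j}'\to X_{j}$ is bijective for $j\leq m$. If it is bijective up to some $j\geq m$, then the composite of the surjections
\begin{equation*}
\Ind_{I}^{P_{j+1}}(X_{j}'/X_{j-1}')\twoheadrightarrow X_{j+1}'/X_{j-1}'\twoheadrightarrow X_{j+1}/X_{j-1}
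\end{equation*}
has kernel $R_{j}=0$, so $X_{j+1}'\to X_{j+1}$ is bijective too. Hence $\pi'\cong\pi$, and the kernel of $C\to\pi$ is finitely generated. But by \cite{Wu21}, Theorem 1.1, this kernel is never finitely generated when $[F:\Qp]\geq2$ and $\pi$ is irreducible supersingular over an algebraically closed field.

\smallskip
\emph{Suppose that $F=\Fq((\varpi))$.} Put $u(c)=\smat{1}{c}{0}{1}$, $\alpha=s\Pi=\smat{\varpi}{0}{0}{1}$, and
\begin{equation*}
\Theta:=\sum_{c\in\Fq}u(c)\alpha\in E[G].
\end{equation*}
A finite dimensional irreducible representation of $G$ over $E$ is a character, whereas $\pi$ contains both $\sigma_{0}$ and $\sigma_{0}^{s}$. So $\pi$ is infinite dimensional, and $X_{j}\neq X_{j-1}$ for all $j\geq 1$. Take an even $j\geq m$ and $x\in X_{j}\setminus X_{j-1}$. Since $R_{j}=0$, we have $\Pi x\in X_{j+1}\setminus X_{j}$. Since $R_{j+1}=0$ and the cosets $u(c)sI$ are distinct from each other and from $I$, we have $\Theta x\in X_{j+2}\setminus X_{j+1}$. Repeating this, we get $\Theta^{i}x\neq0$ for all $i$.

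We reach a contradiction by showing in four steps that every $x\in\pi$ is killed by a power of $\Theta$. Let $U_{n}$ and $U_{n}^{-}$ be the groups of upper and lower unipotent matrices with off-diagonal entry in $\varpi^{n}\mathcal{O}$, and let $H_{1}$ be the group of diagonal matrices in $I_{1}$.

(a) Let $x$ be fixed by $I_{1}$. We may assume that it is an eigenvector of $H$. For every character $\chi$, the vector $\sum_{c}[u(c)s,1]\in\Ind_{I}^{K}\chi$ is fixed by $I_{1}$ and generates an irreducible $K$-representation (\cite{CL76}, see \cite{Pas04}, Section 3). Hence $\Theta x=\sum_{c}u(c)s\Pi x$ lies in the span of the $v_{\sigma}$. Now $\Theta v_{\sigma}=\sum_{c}u(c)sv_{\sigma^{s}}$ is a multiple of $v_{\sigma^{s}}$ on which $H$ acts by $\chi_{\sigma}$. It is zero if $\chi_{\sigma}\neq\chi_{\sigma}^{-1}$, and also if $\dim\sigma^{s}=1$. In all cases $\Theta^{2}v_{\sigma}=0$, so $\Theta^{3}x=0$.

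(b) Let $x$ be fixed by $U_{0}H_{1}$. Then it is fixed by the group $J_{n}=U_{0}H_{1}U_{n}^{-}$ for some $n\geq1$. If $n\geq2$, then $\alpha J_{n}\alpha^{-1}=U_{1}H_{1}U_{n-1}^{-}$ is a subgroup of $J_{n-1}$ with left coset representatives $u(c)$, $c\in\Fq$. So $\Theta x$ is fixed by $J_{n-1}$. Thus $\Theta^{n-1}x$ is fixed by $J_{1}=I_{1}$, and (a) applies.

(c) Let $x$ be fixed by $U_{0}$. The operator $\Theta$ preserves $\pi^{U_{0}}$ and commutes with $H_{1}$ on this space. Let $\mathfrak{a}$ be the augmentation ideal of $E[H_{1}]$. As $H_{1}$ is pro-$p$, we have $\mathfrak{a}^{\ell}x=0$ for some $\ell$. By induction on $\ell$, some $\Theta^{i}$ kills the finite dimensional space $\mathfrak{a}x$. Then $\Theta^{i}x$ is fixed by $U_{0}H_{1}$, and (b) applies.

(d) Let $x$ be arbitrary, and let $\mathfrak{b}$ be the augmentation ideal of $E[U_{0}]$. By the same kind of induction, we may assume that $\Theta^{i}\mathfrak{b}x=0$ for some $i$. The matrices $u(c_{0}+\cdots+c_{i-1}\varpi^{i-1})$ with $c_{0},\ldots,c_{i-1}\in\Fq$ form a group $U'$, because $F$ has characteristic $p$. We have $U_{0}=U'\times U_{i}$ and $\Theta^{i}=\sum_{u'\in U'}u'\alpha^{i}$. So $\Theta^{i}x$ is fixed by $U'$. It is also fixed by $U_{i}=\alpha^{i}U_{0}\alpha^{-i}$, since
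\begin{equation*}
(\alpha^{i}u\alpha^{-i}-1)\Theta^{i}x=\Theta^{i}(u-1)x=0\qquad\text{for all }u\in U_{0}.
\end{equation*}
Now (c) applies to $\Theta^{i}x$.
\end{proof}

The next proposition is the main step. It turns a distant relation into a free parameter. Note that the element $r$ in it does not depend on $t$.

\begin{proposition}\label{twist}
Let $g$ be a good gluing over $E$, and let $n\geq n_{0}$. There exists $r\in E[G]$ with the following property. For every element $t$ of an extension of $E$, there is a gluing $g(t)$ over $E(t)$ which agrees with $g$ to level $n$ and for which $rv=tv$.
\end{proposition}

\begin{proof}
Since $\pi_{g}^{K_{n}}$ is finite dimensional, Proposition \ref{relations} gives $j\geq1$ such that $\pi_{g}^{K_{n}}\subseteq X_{j-1}$ and $R_{j}\neq0$. Put $P=P_{j+1}$, and let $\tau$ be an irreducible quotient of $R_{j}$. If $P=K$, then $\tau$ is a weight, so it occurs in $\soc_{K}\Omega_{E}$. If $P=N$, then $I_{1}$ acts trivially on $\tau$, and $\tau|_{I}$ has some $\chi_{\sigma}$ as a quotient. In this case $\tau$ embeds in $\Ind_{I}^{N}\chi_{\sigma}\cong Ev_{\sigma}\oplus Ev_{\sigma^{s}}$. In both cases we obtain a non-zero $P$-equivariant map
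\begin{equation*}
\delta:R_{j}\longrightarrow\Omega_{E}\qquad\text{with}\qquad\delta(R_{j})\subseteq\soc_{K}\Omega_{E}.
\end{equation*}

As $\Omega_{E}$ is injective for $P$, the map $\delta$ extends to $\Ind_{I}^{P}(X_{j}/X_{j-1})$. The extension has the form $[\gamma,x]\mapsto\gamma h(x)$, for an $I$-equivariant map $h:X_{j}\to\Omega_{E}$ which kills $X_{j-1}$. By the choice of $j$,
\begin{equation*}
X_{j}\cap\big(X_{j-1}+\Omega_{E}^{K_{n}}\big)=X_{j-1}.
\end{equation*}
As $\Omega_{E}$ is injective for $I$, we may therefore extend $h$ to an $I$-endomorphism of $\Omega_{E}$ which kills $X_{j-1}+\Omega_{E}^{K_{n}}$. Put $\phi_{t}=1+th$. Let $g(t)$ be obtained from $g$ by replacing $g_{P}$ with $g_{P}\phi_{t}$ and keeping the other component. This gluing agrees with $g$ to level $n$, so it is good. We denote its action by $*$. Thus $\gamma*x=\phi_{t}^{-1}\gamma\phi_{t}x$ for $\gamma\in P$, and the action of $P_{j}$ is unchanged.

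We claim that
\begin{equation}\label{unchanged}
(\gamma_{j}\cdots\gamma_{1}\gamma_{0})*v=\gamma_{j}\cdots\gamma_{1}\gamma_{0}v\qquad\text{whenever }\gamma_{\ell}\in P_{\ell}\text{ for all }\ell.
\end{equation}
Indeed, by induction the factor $\gamma_{\ell}$ is applied to a vector of $X_{\ell}$. If $P_{\ell}\neq P$, there is nothing to check. If $P_{\ell}=P$, then $\ell\leq j-1$, and the two actions of $P$ agree on $X_{j-1}$ because this space is $P$-stable and fixed pointwise by $\phi_{t}$.

Choose $\rho=\sum_{i}[\beta_{i},x_{i}+X_{j-1}]\in R_{j}$ with $\delta(\rho)\neq0$, where $\beta_{i}\in P$ and $x_{i}\in X_{j}$. Then
\begin{equation*}
y:=\sum_{i}\beta_{i}x_{i}\in X_{j-1}\qquad\text{and}\qquad\sum_{i}\beta_{i}h(x_{i})=\delta(\rho).
\end{equation*}
Write $x_{i}=a_{i}v$ and $y=bv$, where $a_{i}$ and $b$ are $E$-linear combinations of products as in (\ref{unchanged}). Put $r'=\sum_{i}\beta_{i}a_{i}-b\in E[G]$. Since $\phi_{t}$ fixes $y$ and $\delta(\rho)$, we find
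\begin{equation*}
r'*v=\phi_{t}^{-1}\Big(\sum_{i}\beta_{i}\big(x_{i}+th(x_{i})\big)\Big)-y=\phi_{t}^{-1}\big(y+t\delta(\rho)\big)-y=t\delta(\rho).
\end{equation*}

The vector $\delta(\rho)$ is non-zero and lies in the multiplicity-free $K$-socle. So there are $c\in E[K]$ and a weight $\sigma$ with $c\,\delta(\rho)=v_{\sigma}$. Then $(cr')*v=tv_{\sigma}$ for every $t$. Taking $t=1$ shows that $\sigma\subseteq\pi_{g(1)}$, so $\sigma\in\Sigma$ by Lemma \ref{good} (1). By Lemma \ref{good} (2), the element $r=e_{\sigma}cr'$ satisfies $r*v=tv$ for every $t$.
\end{proof}

\section{The infinite family and its fields of definition}

Let $E$ be an extension of the finite field $k$. For a sequence $\lambda=(\lambda_{i})_{i\geq1}$ in $E$, write $k(\lambda)$ for the subfield generated by $k$ and all the $\lambda_{i}$.

\begin{theorem}\label{existence}
To every sequence $\lambda$ in $E$, one can attach a representation $\pi(\lambda)$ of $G$ over $E$ and elements $r_{1},r_{2},\ldots$ of $E[G]$ such that
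\begin{enumerate}
\item $\pi(\lambda)$ is admissible, absolutely irreducible and supersingular, and has a model over $k(\lambda)$,
\item $\sigma_{0}$ occurs exactly once in $\soc_{K}\pi(\lambda)$,
\item $r_{i}$ lies in $k(\lambda_{1},\ldots,\lambda_{i-1})[G]$ and depends only on $\lambda_{1},\ldots,\lambda_{i-1}$, and
\item $r_{i}v=\lambda_{i}v$ for all $i$, where $v$ spans $\sigma_{0}^{I_{1}}\subseteq\pi(\lambda)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $E_{i}=k(\lambda_{1},\ldots,\lambda_{i})$. Starting from $g^{0}$ and $n_{0}$, we define good gluings $g^{i}$ over $E_{i}$ and integers $n_{0}<n_{1}<\cdots$. Given $g^{i-1}$ and $n_{i-1}$, apply Proposition \ref{twist} to them. Let $r_{i}\in E_{i-1}[G]$ be the resulting element, and put $g^{i}=g^{i-1}(\lambda_{i})$. Then $g^{i}$ agrees with $g^{i-1}$ to level $n_{i-1}$, and $r_{i}v=\lambda_{i}v$ for $g^{i}$. By Lemma \ref{persist}, there is $n_{i}>n_{i-1}$ such that this identity holds for every gluing which agrees with $g^{i}$ to level $n_{i}$. We make these choices once for each finite sequence in $E$. Then $g^{i}$, $n_{i}$ and $r_{i+1}$ depend only on $\lambda_{1},\ldots,\lambda_{i}$, which gives (3).

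Every vector of $\Omega$ is fixed by some $K_{n_{i}}$. Hence there is a unique gluing $g$ over $k(\lambda)$ which agrees with $g^{i}$ to level $n_{i}$ for all $i\geq0$. We take $\pi(\lambda)=(\pi_{g})_{E}$. The gluing $g$ is good, so (1) and (2) follow from Lemma \ref{good}. Property (4) holds by the choice of the $n_{i}$.
\end{proof}

\begin{theorem}\label{main}
Let $\pi(\lambda)$ be a family satisfying the properties (1)--(4) of Theorem \ref{existence}, and let $E'$ be any extension of $E$.
\begin{enumerate}
\item[(a)] If $\pi(\lambda)_{E'}\cong\pi(\mu)_{E'}$, then $\lambda=\mu$.
\item[(b)] Let $L$ be a field with $k\subseteq L\subseteq E'$. Then $\pi(\lambda)_{E'}$ has a model over $L$ if and only if $k(\lambda)\subseteq L$.
\item[(c)] If $k(\lambda)=\Fpbar$, then $\pi(\lambda)_{E'}$ has no model over a finitely generated subfield of $E'$. In particular, it has no model over a finite field.
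\end{enumerate}
\end{theorem}

\begin{proof}
(a) By property (2), an isomorphism identifies the lines $E'v$ in the two representations. Suppose that $\lambda_{j}=\mu_{j}$ for all $j<i$. By property (3), the element $r_{i}$ is the same for $\lambda$ and $\mu$. Property (4) then gives $\lambda_{i}=\mu_{i}$.

(b) The condition is sufficient by property (1). Conversely, let $\pi'\subseteq\pi(\lambda)_{E'}$ be a model over $L$. Since $\sigma_{0}$ is finite dimensional and defined over $\Fq$, we have
\begin{equation*}
\Hom_{K}(\sigma_{0},\pi')\otimes_{L}E'=\Hom_{K}(\sigma_{0},\pi(\lambda)_{E'}).
\end{equation*}
This is a line by property (2), so $\pi'$ contains a non-zero multiple $v'$ of $v$. Suppose that $\lambda_{j}\in L$ for all $j<i$. Then $r_{i}\in L[G]$ by property (3), and hence $\lambda_{i}v'=r_{i}v'\in\pi'$. As $\pi'\cap E'v'=Lv'$, we get $\lambda_{i}\in L$.

(c) A model over a finitely generated field gives one over its compositum $L$ with $k$, which is still finitely generated. By (b), $L$ contains $\Fpbar$. This is impossible, because a subfield of a finitely generated field is finitely generated.
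\end{proof}

Taking for $\lambda$ an enumeration of $\Fpbar$ answers both questions of \cite{AHHV}, over every algebraically closed field of characteristic $p$. Part (b) cannot be improved to uncountable fields. Indeed, an irreducible representation of $G$ has countable dimension and each vector has a countable orbit, so it always has a model over a countable field.

Parabolic induction carries the examples to other groups.

\begin{corollary}\label{groups}
Let $\mathcal{G}$ be the group of rational points of a connected reductive group over a non-archimedean local field of residue characteristic $p$. Suppose that $\mathcal{G}$ has a parabolic subgroup $Q=MU$ whose Levi factor $M$ admits a continuous surjective homomorphism onto $PGL_{2}(F)$, with $F\neq\Qp$. Then over every algebraically closed field of characteristic $p$, the group $\mathcal{G}$ has uncountably many admissible irreducible representations with no model over a finitely generated field.

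This applies to $GL_{n}(F)$ for all $n\geq2$, and to every split group over $F$ whose root system has an irreducible component of rank at least $2$.
\end{corollary}

\begin{proof}
Let $k(\lambda)=\Fpbar$, and inflate $\pi(\lambda)$ to $M$. The surjection is an open map, so the inflation is admissible and irreducible. The admissible representation $\Ind_{Q}^{\mathcal{G}}\pi(\lambda)$ has an irreducible subrepresentation $\xi(\lambda)$. By adjunction, the space of coinvariants $\xi(\lambda)_{U}$ surjects onto $\pi(\lambda)$. The $U$-coinvariants of an admissible irreducible representation in characteristic $p$ are zero or irreducible (\cite{HV19}, theorem on adjoint functors in Section I). Hence $\xi(\lambda)_{U}\cong\pi(\lambda)$. Coinvariants commute with extension of scalars, so a model of $\xi(\lambda)$ yields a model of $\pi(\lambda)$ over the same field. The first assertion now follows from Theorem \ref{main} (a) and (c).

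In the groups listed, there is a simple root which pairs to $\pm1$ with some cocharacter, and so maps the split torus onto $F^{\times}$. The Levi subgroup attached to this root then surjects onto its adjoint group $PGL_{2}(F)$.
\end{proof}

The next corollary applies to the mod $p$ cohomology of a tower of Shimura curves. It also applies to the reduction of an admissible unitary Banach representation over a finite extension of $\Qp$.

\begin{corollary}\label{subquotient}
Suppose that $F$ has characteristic $0$ and that $E=k(\lambda)=\Fpbar$. Let $V$ be an admissible representation of $GL_{2}(F)$ over any finite field of characteristic $p$. Then $\pi(\lambda)$ is not a subquotient of $V_{\Fpbar}$.
\end{corollary}

\begin{proof}
As $F$ has characteristic $0$, quotients of $V$ are admissible (see \cite{AHHV}, Section 1). So every non-zero quotient has an irreducible subrepresentation. It follows that $V$ has a continuous well-ordered filtration with admissible irreducible graded pieces $W$. An irreducible subquotient of $V_{\Fpbar}$ is a subquotient of some $W_{\Fpbar}$. Since $\mathrm{End}(W)$ is finite, such a subquotient has a model over a finite field (\cite{HV19}, decomposition theorem in Section I). Now use Theorem \ref{main} (c).
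\end{proof}

Finally, differentiating with respect to the parameters produces self-extensions.

\begin{corollary}\label{ext}
Suppose that $E=k(\lambda)$ and that the $\lambda_{i}$ are algebraically independent over $k$. Then $\Ext^{1}_{G}(\pi(\lambda),\pi(\lambda))$ is infinite dimensional over $E$.
\end{corollary}

\begin{proof}
Write $\pi=\pi(\lambda)$ and fix an $E$-basis of $\pi$. For a $k$-derivation $\partial$ of $E$, let $d:\pi\to\pi$ apply $\partial$ to the coordinates. For $\gamma\in G$, the map $c(\gamma)=d\gamma-\gamma d$ is $E$-linear. The formula $\gamma(x,y)=(\gamma x+c(\gamma)y,\gamma y)$ defines a self-extension of $\pi$. It is smooth, because $c(\gamma)y=0$ when $\gamma$ fixes $y$ and $dy$. Its class depends $E$-linearly on $\partial$. As the space of derivations is infinite dimensional, it is enough to show that the extension does not split when $\partial\neq0$.

Suppose that it splits. Then there is an $E$-linear map $f$ such that $\nabla=d-f$ commutes with $G$. We have $\nabla(ax)=a\nabla x+\partial(a)x$ for $a\in E$ and $x\in\pi$. In particular $\nabla$ is $\Fq[K]$-linear, so property (2) gives $\nabla v=bv$ for some $b\in E$. Let $i$ be minimal with $\partial\lambda_{i}\neq0$. By property (3), $\nabla$ commutes with $r_{i}$. Property (4) now gives
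\begin{equation*}
b\lambda_{i}v=r_{i}\nabla v=\nabla(\lambda_{i}v)=b\lambda_{i}v+\partial(\lambda_{i})v,
\end{equation*}
which is a contradiction.
\end{proof}

\begin{remark}
Two related problems are not settled here. Hauseux, Schmidt and Sorensen point out that the self-extensions of a supersingular representation over a finite field are not known to form a finite dimensional space (\cite{HSS18}, Introduction). Corollary \ref{ext} needs a large coefficient field and does not decide that case. Also, Corollary \ref{groups} does not cover $GL_{n}(\Qp)$ for $n\geq3$.
\end{remark}

\end{document}
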